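\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Outer Billiards on Kites:\\ A First Integral and the Dichotomy Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\startproof{\medskip\noindent{\bf Proof: }}
\def\endproof{$\spadesuit$\medskip}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\fl#1{\lfloor #1\rfloor}

\begin{document}
\maketitle

\begin{abstract}
Schwartz showed, with computer assistance, that every outer billiards
orbit on the Penrose kite is periodic or unbounded in both directions,
and that the unbounded orbits form a set of Hausdorff dimension $1$.
We find an explicit first integral for outer billiards on every
irrational kite, and use it to study how far this result extends.
The dichotomy holds for two infinite families of kites, one of which
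contains the Penrose kite. In both families the unbounded orbits have
dimension less than $2$. In one of them the dimension tends to $2$, at
a rate which we determine up to constants. For almost every kite the
dichotomy is false: bounded aperiodic orbits fill an open set, up to a
null set, and almost every orbit is bounded. The proofs use no computer.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $K$ be a convex polygon. The {\it outer billiards map\/} $T$
reflects a point $p\notin K$ in the vertex $v$ for which $K$ lies to the
right of the ray from $p$ through $v$. Off a countable union of lines,
all iterates of $T$ and $T^{-1}$ are defined. In this paper an
{\it orbit\/} is always defined for all time. Every kite is either a
parallelogram or affinely equivalent to the quadrilateral $K(A)$ with
vertices
$$(-1,0),\qquad (0,1),\qquad (A,0),\qquad (0,-1)$$
for some $A\in(0,1)$. The Penrose kite has $A=\sqrt5-2$.

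Much of the subject grew out of the question of Neumann and Moser
[{\bf M}] whether an orbit can be unbounded. The following results are
the relevant ones for us.
\begin{itemize}
\item On a polygon with rational vertices, all orbits are periodic
[{\bf VS}], [{\bf Ko}], [{\bf GS}]. On a trapezoid all orbits are
bounded, but the periodic ones need not be dense [{\bf G}].
\item Schwartz found unbounded orbits on the Penrose kite [{\bf S1}], and
then on every $K(A)$ with $A$ irrational [{\bf S2}]. Unbounded orbits
also exist for the half-disk [{\bf DF}] and for generic centrally
symmetric $C^1$ tables [{\bf So}].
\item An orbit on $K(A)$ is {\it special\/} if it lies on the lines $y=n$
with $n$ odd. For every irrational $A$, Schwartz [{\bf S2}] proved that
each special orbit is periodic or unbounded in both directions, and that
the periodic ones are dense in these lines. The plaid model [{\bf S4}]
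also describes the special orbits.
\item For the Penrose kite, Schwartz [{\bf S3}, Theorem 1.1] proved the
same dichotomy for {\it all\/} orbits, and showed that the union of the
unbounded orbits has Hausdorff dimension $1$.
\end{itemize}
As far as we know, the Penrose kite is the only irrational kite for which
the dichotomy has been settled for all orbits. It is natural to hope that
the last result holds for every irrational kite. We extend the dichotomy to
infinitely many kites, and we show that both halves of this hope are false.

\subsection{Resonant Kites}

Let $U(A)$ be the union of the unbounded orbits on $K(A)$. We call $K(A)$
{\it resonant\/} if $1/A-A$ or $1/A+A$ is an even integer. This gives the
two families
\begin{equation}\label{families}
A=\sqrt{r^2+1}-r\quad(r\ge1),\qquad\qquad A=r-\sqrt{r^2-1}\quad(r\ge2).
\end{equation}
The Penrose kite is the case $r=2$ of the first family.

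\begin{theorem}\label{main1}
On a resonant kite, every orbit is either periodic or unbounded in both
directions.
\end{theorem}

\begin{theorem}\label{main2}
There are absolute constants $C_1,C_2>0$ such that
$$\dim U(A)\le 2-\frac{C_1}{\log(1/A)}$$
for every resonant kite, and
$$\dim U(A)\ge 2-\frac{C_2}{\log(1/A)}$$
for every kite in the second family. In particular, on a resonant kite
almost every point is periodic.
\end{theorem}

So the dimension is not always $1$, and no bound smaller than $2$ holds
for all resonant kites.

\subsection{Typical Kites}

\begin{theorem}\label{main3}
There is an open dense set $G\subset(0,1)$, containing every irrational
number that is not badly approximable, with the following property. If
$A\in G$ is irrational, then the plane contains a nonempty open set $V$,
disjoint from $K(A)$, such that every orbit meeting $V$ is bounded and
aperiodic.
\end{theorem}

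Thus the irrational parameters which satisfy the dichotomy form a nowhere
dense set of measure zero. For $A$ as in Theorem \ref{main3}, the periodic
points are not dense in the complement of the kite. Both statements contrast
with the behavior of the special orbits. Nevertheless, unbounded orbits
remain rare.

\begin{theorem}\label{main4}
For almost every $A$ the following holds. For almost every $y$, all
orbits meeting the line $\R\times\{y\}$ are bounded. In particular $U(A)$
has area zero.
\end{theorem}

\subsection{Discussion}

All four theorems come from a conserved quantity, which we call the
{\it level\/} of an orbit. It is the difference of two Birkhoff sums of
the same length, one for the circle rotation by $(1+A)/2$ and one for the
rotation by $(1+1/A)/2$. The resonant kites are those for which the two
rotations agree up to sign. In that case the sums sometimes cancel term by
term, and this creates walls which aperiodic orbits cannot cross.

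Several ideas here have earlier sources. The recurrence of \S2 is a form of
Schwartz's pinwheel map and arithmetic graph [{\bf S2}]. He observed
experimentally that the graph can follow a multigrid of lines
[{\bf S3}, \S4.5], and the level is a signed count of such lines. Our walls
play a role like that of the walls in his Hexagrid Theorem for special
orbits [{\bf S2}]. Describing lattice curves as level sets of a sum of
one-variable functions is the basic tool in corner percolation [{\bf P}].
Hooper [{\bf H}] studied a quasi-periodic version of that model.

Two questions remain open. We do not decide the dichotomy for the badly
approximable parameters that are neither resonant nor in $G$. Also, we do
not compute $\dim U(A)$ exactly. In particular we give a new proof of the
dichotomy for the Penrose kite, but not of the value $1$.

\subsection{Overview of the Paper}

In \S2 we reduce outer billiards to an integer recurrence.
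In \S3 we construct the first integral and derive two crossing lemmas.
In \S4 we prove Theorem \ref{main1} and the upper bound in Theorem
\ref{main2}. In \S5 we prove the lower bound.
In \S6 we prove Theorems \ref{main3} and \ref{main4}.

We write $\{t\}$ for the fractional part of $t$ and $\|t\|$ for the
distance from $t$ to $\Z$. A {\it half-integer\/} is an element of
$\Z+\frac12$. The parameter $A$ is always irrational.

\section{The Return Map}

\subsection{Coordinates}

Put
$$a=\frac{1+A}2,\qquad a^*=\frac{1+1/A}2,\qquad s=\frac{1-A}{1+A},
\qquad w=(a,a).$$
Then $a(1+s)=1$ and $a^*(1-s)=1$. The map
$(x,y)\mapsto\frac14(x+1-y,\,x+1+y)$ carries $K(A)$ to the kite $K$ with
vertices $0$, $(\frac12,0)$, $w/2$, $(0,\frac12)$. We use these
coordinates from now on. For $p=(x,y)$ we have
$$T(p)=\begin{cases}
-p& x>0,\ y<0,\\
(1,0)-p& y>0,\ x+sy>\frac12,\\
w-p& x+sy<\frac12<y+sx,\\
(0,1)-p& x<0,\ y+sx<\frac12.
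\end{cases}$$

Let $\Omega=\{x>0,\ 0<y<1\}-K$. Suppose $p=(x,y)\in\Omega$ has an orbit.
Let $z(p)$ be the point of $(x+\Z)\times\{\fl x+y\}$ in the strip
$|x+sy|<\frac12$. Let $z'(p)=z(p)-k(p)w$, where the integer $k(p)$ is
chosen to put this point in the strip $|y+sx|<\frac12$.

\begin{lemma}[Return]
Every orbit meets $\Omega$ infinitely often in both directions. If
$p\in\Omega$ and $z'(p)=(x',y')$, then the next point of the orbit in
$\Omega$ is $(-x',\{-y'\})$. The point $z(p)$ lies on the orbit, and
$k(p)\ge0$. A half-orbit is bounded if and only if $k$ is bounded along it.
\end{lemma}

\startproof
The map $T$ sends points with $y<0$ to points with $y>0$, so consider a
point with $y>0$. The formula for $T$ gives the following rules.
\begin{enumerate}
\item If $x>1$, then $T^2$ adds $(-1,1)$.
\item If $x<1$ and $x+sy>\frac12$, then $T^2$ adds $(-1,0)$.
\item If $x+sy<\frac12<y+sx$ and $y>a$, then $T^2$ adds $-w$.
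\item If $x<0$, $y+sx<\frac12$ and $y>1$, then $T^2$ adds $(0,-1)$.
\item Otherwise $T$ maps the point into $\Omega$.
\end{enumerate}
An orbit goes through these stages in order, though some may be empty.

Start at $p\in\Omega$. Stage 1 ends at $(\{x\},\fl x+y)$ and Stage 2 ends at
$z(p)$. There $y+sx=(1-s^2)y+s(x+sy)>-\frac12$, so $k(p)\ge0$.
If $y'>0$, then Stage 3 ends at $z'(p)$, Stage 4 ends at $(x',\{y'\})$,
and $T$ maps this point to $(-x',\{-y'\})$. If $y'<0$, then Stage 3 ends
at $z'(p)+w$, which $T$ maps to $-z'(p)=(-x',\{-y'\})$. The intermediate
points have $x<0$, $y<0$ or $y>1$, so they are not in $\Omega$. The orbit
would hit a singular line if any of the inequalities above were an equality.

Stages 1--4 preserve $x+y$, $y$, $y-x$ and $x$ respectively. On its own
region, each of these functions is comparable in size to the norm, up to
additive constants. So all points visited before an arrival in $\Omega$
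have comparable norms, and between two returns these are comparable to
$k+1$. This proves the last claim. It also bounds the time needed to reach
$\Omega$ in terms of the arrival point, so backward orbits meet $\Omega$
infinitely often.
\endproof

\subsection{The Recurrence}

Let $p_i$, $i\in\Z$, be the successive points of an orbit in $\Omega$. Put
$$z_i=(-1)^iz(p_i),\qquad z_i'=(-1)^iz'(p_i),\qquad k_i=k(p_i).$$
For non-integers $x,y$ we have $\fl{-x}+\{-y\}=-(\fl x+\{y\})$. So the
Return Lemma says, for both parities of $i$, that if $z_i'=(x,y)$ then
$z_{i+1}\in(x+\Z)\times\{\fl x+\{y\}\}$.

Choose a {\it base point\/} $(x_0,y_0)\in z_0+\Z^2+\Z w$ with
$0\le x_0-y_0<1$, and put
$$c=\frac{x_0+y_0}2,\qquad d=x_0-y_0 .$$
We call $(c,d)$ the {\it parameters\/} of the orbit. The whole orbit lies
in $\pm(x_0,y_0)+\Z^2+\Z w$. If it meets the line of height $y$ in the
original coordinates, then $d\equiv\pm y/2$ mod $1$.

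There are unique integers $j_i,m_i,n_i$ with
$$z_i=(x_0,y_0)+(m_i,n_i)+j_iw,\qquad
z_i'=(x_0,y_0)+(m_i,n_i)+j_{i+1}w .$$
Define
$$\chi(t)=\fl{t+d/2}-\fl{t-d/2},\qquad e(j)=\chi(c+ja),$$
$$f(n)=\fl{sn+x_0+sy_0+\tfrac12},\qquad g(m)=\fl{sm+y_0+sx_0+\tfrac12}.$$
Here $\chi$ is the indicator function of $[-d/2,d/2)+\Z$. The two strip
conditions and the rule for $z_{i+1}$ become
\begin{equation}\label{rec}
m_i=-j_i-f(n_i),\qquad j_{i+1}=-n_i-g(m_i),\qquad n_{i+1}=m_i+e(j_{i+1}).
\end{equation}
Any pair $(j_i,n_i)\in\Z^2$ determines a unique solution of (\ref{rec}) for
all time. An orbit is periodic if and only if its solution is periodic.

Call $(c,d)$ {\it generic\/} if $(x_0,y_0)+\Z^2+\Z w$ misses the four lines
extending the sides of $K$. This excludes countably many lines of
parameters. For generic parameters, every solution with some
$j_i\ne j_{i+1}$ comes from an orbit, after a shift of the index. Indeed,
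$z_i\notin\pm K$, so one of $\pm z_i$ has the form $z(p)$.

We use $k_i=(-1)^i(j_i-j_{i+1})$ as a vertical coordinate and
$\sigma_i=m_i+n_i$ as a horizontal one. Define
$$\tau(\sigma)=-\frac{\sigma+2c}{2a}.$$
Adding the first two equations of (\ref{rec}) gives
\begin{equation}\label{center}
\Big|\frac{j_i+j_{i+1}}2-\tau(\sigma_i)\Big|<1 .
\end{equation}
Also $n_i-f(n_i)=\sigma_i+j_i$. So if $k_i$ and $\sigma_i$ are both bounded
along a half-orbit, then $(j_i,n_i)$ is bounded and the orbit is periodic.

\section{The First Integral}

\subsection{The Main Result}

For half-integers $\nu$, define
$$b(\nu)=\chi(c/A+\nu a^*).$$
For a set $J$, let $e[J]$ and $b[J]$ be the sums of $e$ and $b$ over $J$.
When $J$ is a real interval, its endpoints count with weight $\frac12$, and
an interval of length zero has sum zero. Put
$$u_i=j_i,\qquad v_i=\frac{j_{i-1}+j_{i+1}}2,\qquad
\lambda_i=\frac{\sigma_{i-1}+\sigma_i}2,$$
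and let $I_i$ be the interval with endpoints $u_i$ and $v_i$. Its length is
$(k_{i-1}+k_i)/2$. By (\ref{center}), its center is within $1$ of
$\tau(\lambda_i)$.

\begin{theorem}[First Integral]
Along any orbit, $k_i$ and $\sigma_i$ change by at most $1$ at each step,
and the number
$$\ell=e[I_i]-b[I_i+\lambda_i]$$
does not depend on $i$. If the orbit is aperiodic, then $\ell$ is a
half-integer.
\end{theorem}

We call $\ell$ the {\it level\/} of the orbit.

\startproof
{\bf Step 1.} By (\ref{rec}) we may define
$$\eps_i=n_i-m_{i-1}=e(j_i),\qquad
\delta_i=n_{i-1}-m_i=f(n_i)-g(m_{i-1}),$$
$$\delta_i'=f(n_{i-1})-g(m_i).$$
Since $s+(1-s)d<1$, we have $f(n)-g(m)\in\{0,1\}$ whenever
$n-m\in\{0,1\}$. Hence $\eps_i$, then $\delta_i$, then $\delta_i'$ lie in
$\{0,1\}$. Again by (\ref{rec}),
\begin{equation}\label{steps}
j_{i+1}-j_{i-1}=\delta_i'-\eps_i,\quad
n_{i+1}-n_{i-1}=\eps_{i+1}-\delta_i,\quad
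\sigma_i-\sigma_{i-1}=\eps_i-\delta_i .
\end{equation}
This proves the first claim.

\medskip\noindent{\bf Step 2.} Let $B=f-g$, a function from $\Z$ to
$\{0,1\}$. Let $\hat e$ be a function on $\R$ with
$\hat e(x)-\hat e(x')=e[[x',x]]$ for $x'\le x$, and define $\hat b$ and
$\hat B$ in the same way. Put
$$V_i=\hat e(u_i)-\hat e(v_i),\qquad
X_i=\hat B\Big(\frac{m_{i-1}+n_i}2\Big),\qquad
Y_i=\hat B\Big(\frac{m_i+n_{i-1}}2\Big),$$
and $W_i=V_i-X_i+Y_i$. By (\ref{steps}),
$$2(\hat e(u_{i+1})-\hat e(v_i))=\eps_{i+1}(\delta_i'-\eps_i),\qquad
2(\hat e(v_{i+1})-\hat e(u_i))=\eps_i(\delta_{i+1}'-\eps_{i+1}).$$
Therefore $2(V_i+V_{i+1})=\eps_{i+1}\delta_i'-\eps_i\delta_{i+1}'$. Next,
\begin{align*}
2(X_{i+1}-Y_i)&=(\eps_{i+1}-\delta_i)B(m_i)
 =\eps_{i+1}\delta_i'-\delta_i\delta_{i+1},\\
2(Y_{i+1}-X_i)&=(\eps_i-\delta_{i+1})B(n_i)
 =\eps_i\delta_{i+1}'-\delta_i\delta_{i+1}.
\end{align*}
To check the last equality on the first line, note that $B(m_i)=\delta_i'$
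if $\delta_i=0$, that $B(m_i)=\delta_{i+1}$ if $\eps_{i+1}=0$, and that
$\delta_i'=\delta_{i+1}$ if $\eps_{i+1}=\delta_i=1$. For the second line,
$B(n_i)=\delta_{i+1}'$ if $\delta_{i+1}=0$, $B(n_i)=\delta_i$ if
$\eps_i=0$, and $\delta_{i+1}'=\delta_i$ if $\eps_i=\delta_{i+1}=1$.
Combining the three identities gives $W_{i+1}=-W_i$.

\medskip\noindent{\bf Step 3.} Counting the terms of weight $\frac12$, we get
$$2W_i\equiv\eps_i+\eps_{i+1}{\bf 1}_{\delta_i'=\eps_i}
+(1-\eps_i)\delta_i+(1-\delta_i)\delta_i'\pmod 2 .$$
The right side is odd if $\delta_i'\ne\eps_i$, and otherwise it has the
parity of $\eps_{i+1}-\delta_i$. So if $W_i$ is an integer, (\ref{steps})
gives $(j_{i+1},n_{i+1})=(j_{i-1},n_{i-1})$, and the orbit is periodic.

\medskip\noindent{\bf Step 4.} The functions $F(n)=n-f(n)$ and
$G(m)=m-g(m)$ are nondecreasing, and $G-F=B$. For a half-integer $\nu$,
$$F(n)>\nu\iff n>\frac cA+\nu a^*+\frac d2,\qquad
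G(m)>\nu\iff m>\frac cA+\nu a^*-\frac d2 .$$
Hence
\begin{equation}\label{thresh}
\min\{n:F(n)>\nu\}-\min\{m:G(m)>\nu\}=b(\nu).
\end{equation}
So the relation $F(l)<\nu<G(l)$ is an increasing bijection between the
integers $l$ with $B(l)=1$ and the half-integers $\nu$ with $b(\nu)=1$.

Let $(l,\nu)$ be such a pair, and suppose $n-m\in\{0,1\}$. If $l<(m+n)/2$,
then $F(n)$ and $G(m)$ both exceed $\nu$. If $l>(m+n)/2$, both are less
than $\nu$. If $l=m=n$, their mean is $\nu$. With a suitable additive
constant, it follows that
$$\hat B\Big(\frac{m+n}2\Big)=\hat b\Big(\frac{F(n)+G(m)}2\Big).$$
By (\ref{rec}) we have $F(n_i)=\sigma_i+j_i$ and $G(m_i)=\sigma_i+j_{i+1}$.
Thus $X_i=\hat b(u_i+\lambda_i)$ and $Y_i=\hat b(v_i+\lambda_i)$. Since
$(-1)^i(u_i-v_i)\ge0$, we conclude that $\ell=(-1)^iW_i$.
\endproof

\subsection{Columns and Rows}

Let $\lambda$ be a half-integer. An orbit {\it crosses column\/} $\lambda$
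at time $i$ if $\lambda_i=\lambda$. This is the only way for $\sigma$ to
get from one side of $\lambda$ to the other. We call $|I_i|$ the
{\it height\/} of the crossing.

\begin{lemma}[Column]
If an orbit crosses column $\lambda$ at time $i$, then
$$\ell=\sum_{j\in I_i}\big(e(j)-b(j+\lambda)\big),\qquad
\sigma_i-\sigma_{i-1}=e(u_i)-b(u_i+\lambda),$$
where the endpoints of $I_i$ have weight $\frac12$. Conversely, suppose
that $(c,d)$ is generic, and that $u$ is an integer with
$e(u)\ne b(u+\lambda)$ and $|u-\tau(\lambda)|\ge2$. Then some orbit with
parameters $(c,d)$ crosses column $\lambda$ with $u_i=u$.
\end{lemma}

\startproof
The first formula restates the theorem. Put $\nu=u_i+\lambda$. The numbers
$F(n_i)$ and $G(m_{i-1})$ are $\nu\pm\frac12$, and their difference is
$\sigma_i-\sigma_{i-1}=\eps_i-\delta_i$. If this is $1$, then $e(u_i)=1$
and $G(n_i-1)<\nu<F(n_i)$, so $b(\nu)=0$ by (\ref{thresh}). If it is $-1$,
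then $e(u_i)=0$ and $F(n_i)<\nu<G(n_i)$, so $b(\nu)=1$.

For the converse, take the solution with $j_i=u$ and
$n_i=\min\{m:G(m)>u+\lambda\}$. By (\ref{thresh}), $F(n_i)$ and
$G(m_{i-1})$ lie on opposite sides of $u+\lambda$, so $\lambda_i=\lambda$.
Since $|I_i|>2$, we have $j_i\ne j_{i+1}$, and the solution comes from an
orbit.
\endproof

Let $q\ge1$ be an integer. An orbit {\it passes through row\/} $q$ if there
are times $i<i'$ with $k_i=\dots=k_{i'-1}=q$ and
$\{k_{i-1},k_{i'}\}=\{q-1,q+1\}$. A {\it $q$-window\/} is a set of $q$
consecutive integers, or of $q$ consecutive half-integers.

\begin{lemma}[Row]
Suppose an orbit of half-integer level $\ell$ passes through row $q$, and
put $\sigma=\sigma_i$. For each choice of sign there are $q$-windows $J$
and $J'$, centered within $3$ of $\tau(\sigma)$ and of
$\tau(\sigma)+\sigma$ respectively, such that
$$e[J]-b[J']=\ell\pm\tfrac12 .$$
\end{lemma}

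\startproof
For $i\le h<i'$ the pair $\{j_h,j_{h+1}\}$ is constant, say $\{j,j+q\}$.
Let $N=e(j+1)+\dots+e(j+q-1)$, $\alpha=e(j)$ and $\alpha'=e(j+q)$. The two
integer $q$-windows in $[j,j+q]$ have sums $N+\alpha$ and $N+\alpha'$. These
are our candidates for $J$.

One of the intervals $I_i,I_{i'}$ is $[j,j+q]$ with one end moved inward by
$\frac12$. Call it $I^-$. The other, $I^+$, has one end moved outward by
$\frac12$. Let $\lambda^\pm$ be the corresponding values among
$\lambda_i,\lambda_{i'}$. Each interval $I^\pm+\lambda^\pm$ has exactly one
half-integer endpoint. Including this endpoint in the first case and
omitting it in the second, we get $q$-windows $J^\pm$ with
$$b[J^-]=\lceil e[I^-]-\ell\,\rceil,\qquad b[J^+]=\fl{e[I^+]-\ell}.$$
These are our candidates for $J'$. All four candidates are centered as
claimed, by (\ref{center}).

Since $e[I^-]$ is $N$ or $N+\frac12$, we have $b[J^-]=N+\frac12-\ell$. So
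$J^-$ yields the differences $\ell-\frac12+\alpha$ and
$\ell-\frac12+\alpha'$. This suffices if $\alpha\ne\alpha'$. If
$\alpha=\alpha'$, then $e[I^+]=N+\frac32\alpha$, and $J^+$ yields the
missing difference $\ell+\frac12-\alpha$.
\endproof

\section{Resonant Kites}

In this section $K(A)$ is resonant. Let $\varsigma=1$ for the first family
in (\ref{families}) and $\varsigma=-1$ for the second. Then
$a^*\equiv\varsigma a$ mod $1$. Put
$\Delta(\lambda)=\varsigma(c/A+\lambda a^*)-c$. We have
\begin{equation}\label{res}
b(j+\lambda)=\chi\big(\varsigma(c+ja+\Delta(\lambda))\big),\qquad
\Delta(\lambda+1)\equiv\Delta(\lambda)+a\pmod 1 .
\end{equation}
Away from its discontinuities, $\chi$ is even. Therefore
\begin{equation}\label{agree}
\|\Delta(\lambda)\|<\min(\|x_0+ja\|,\|y_0+ja\|)\quad\Longrightarrow\quad
b(j+\lambda)=e(j).
\end{equation}
In the second family $2aa^*=r+1$, so $\Delta(\frac12)$ is an integer when
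$c$ is one of the numbers
\begin{equation}\label{cL}
c_L=\frac{La}{r+1}-\frac14,\qquad L\in\Z .
\end{equation}

\subsection{Proof of Theorem \ref{main1}}

Suppose an aperiodic orbit has $k_i\le R$ for all $i\ge0$. The backward
case is the same. Choose a value $c^*$ of $c$ for which
$\Delta(\frac12)\in\Z$. If $\varsigma=-1$, we also require
$c^*\pm d/2\notin\Z+a\Z$. This is possible because $c_0,c_1,c_2$ are
distinct mod $\Z+a\Z$.

There is $\delta>0$ such that, for all $c\in[c^*,c^*+\delta)$,
$$b(j+\tfrac12)=e(j)\qquad\text{whenever}\qquad |j-\tau(\tfrac12)|\le R+1 .$$
For $\varsigma=-1$ this follows from (\ref{agree}). For $\varsigma=1$, the
two sides are $\chi(c^*+ja+(c-c^*)/A)$ and $\chi(c^*+ja+(c-c^*))$, and
$\chi$ is a right-continuous step function. For such $c$, the Column Lemma
shows that an orbit crossing column $\frac12$ at height at most $R$ has
level $0$. So it is periodic.

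Now move the base point of our orbit by $(t,t)+lw$, where $t,l\in\Z$. This
keeps $d$ and $k_i$, replaces $c$ by $c+t+la$, and replaces $\sigma_i$ by
$\sigma_i-2t$. Since $a$ is irrational, there are arbitrarily large
positive and negative $t$ for which some $l$ puts $c+t+la$ in
$[c^*,c^*+\delta)$. For each such $t$, the forward orbit cannot cross the
column originally labelled $2t+\frac12$. Hence $\sigma_i$ is bounded for
$i\ge0$, and the orbit is periodic. This is a contradiction.
\endproof

\subsection{Traps}

\begin{lemma}[Trap]
Let $q\ge20$ be an integer and $\lambda$ a half-integer. Suppose that
\begin{enumerate}
\item $b(j+\lambda)=e(j)$ for $|j-\tau(\lambda)|\le3q$;
\item $e(j+q)=e(j)$ for $|j-\tau(\lambda+q)|\le q/2+10$.
\end{enumerate}
Then every orbit with $\lambda<\sigma_0<\lambda+q$ and $k_0<q$ is periodic.
\end{lemma}

\startproof
Suppose the orbit is aperiodic, so that $\ell$ is a half-integer. Put
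$\tau'=\tau(\lambda+q)$, and note that $0<\tau(\lambda)-\tau'<q$.
By (1), the orbit cannot cross column $\lambda$ at height at most $q+1$.
For $j$ in the range of (2) we have $b(j+\lambda+q)=e(j+q)=e(j)$, so the
same is true of column $\lambda+q$.

Suppose the orbit passes through row $q$ with $\lambda<\sigma<\lambda+q$.
Both $\tau(\sigma)$ and $\tau(\sigma)+\sigma-\lambda$ lie in
$[\tau',\tau'+q]$. So, in the Row Lemma, $J$ and $J'-\lambda$ are centered
within $3$ of this interval. By (2), $e$ has the same sum on all such
windows. By (1), $b[J']=e[J'-\lambda]$. Thus $e[J]-b[J']=0$ for both signs,
which is impossible. So $k_i$ and $\sigma_i$ stay bounded, a contradiction.
\endproof

\subsection{The Upper Bound}

For integers $\sigma$ and $R$, let $X\subset[0,1)^2$ be the set of
parameters $(c,d)$ of aperiodic orbits with $\sigma_0=\sigma$ and
$k_0\le R$. The set $U(A)$ is covered by countably many affine images of
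such sets. So it suffices to bound $\dim X$.

Call a convergent $p/q$ of $a$ {\it admissible\/} if $\omega=qa-p$
satisfies $q|\omega|<1/\sqrt5$. By Borel's theorem, one of any three
consecutive convergents is admissible. The number $a$ is a root of an
integer quadratic with leading coefficient $2$, and its conjugate $\bar a$
satisfies $|a-\bar a|<1/A$. From $2|qa-p|\,|q\bar a-p|\ge1$ we get
$q|\omega|\ge A/2$ for all large convergents. Hence large consecutive
denominators have ratio at most $2/A$, and large consecutive admissible
denominators have ratio at most $(2/A)^3$.

Let $\kappa$ be a small absolute constant, and let $q>R+30$ be admissible.
Call $(c,d)$ {\it good\/} if there is a half-integer
$\lambda\in(\sigma-q,\sigma)$ such that $\|\Delta(\lambda)\|<\kappa/q$ and,
for both $\xi=x_0$ and $\xi=y_0$,
\begin{itemize}
\item $\|\xi+ja\|>4\kappa/q$ for $|j-\tau(\lambda)|\le4q$;
\item the interval from $\xi+ja$ to $\xi+ja+\omega$ is at distance more
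than $4\kappa/q$ from $\Z$ for $|j-\tau(\lambda+q)|\le q/2+11$.
\end{itemize}
Changing $c$ and $d$ by at most $\kappa A/q$ changes $\Delta(\lambda)$ by at
most $2\kappa/q$, and $\xi$ by at most $\kappa/q$. So, by (\ref{agree}), the
Trap Lemma applies throughout this neighborhood of a good point. The
neighborhood is therefore disjoint from $X$.

\begin{lemma}
There is an absolute constant $C$ such that the good points occupy a
proportion at least $\kappa/20$ of every square in $[0,1)^2$ with side at
least $C/q$.
\end{lemma}

\startproof
Any $q$ consecutive multiples of $a$ are $1/(2q)$-separated mod $1$, and an
arc of length $l$ contains $lq+O(1)$ of them. There are $q$ choices for
$\lambda$, and $\Delta(\lambda)$ is an affine function of $c$ whose slope
has modulus at least $1$. By (\ref{res}), when $C$ is large, a proportion
at least $\kappa$ of the values of $c$ admit a $\lambda$ with
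$\|\Delta(\lambda)\|<\kappa/q$.

Fix such $c$ and $\lambda$, and let $d$ vary. Recall that $\xi=c\pm d/2$.
The first condition excludes arcs of length $8\kappa/q$ for at most $8q+1$
consecutive $j$. The second excludes arcs of length $|\omega|+8\kappa/q$
for at most $q+23$ consecutive $j$. So the proportion of excluded $d$ is at
most
$$2\big(q|\omega|+O(\kappa)+O(1/C)\big)\le 2/\sqrt5+O(\kappa)+O(1/C).$$
This is less than $0.95$ for suitable $\kappa$ and $C$.
\endproof

Let $M=\lceil 8C/(\kappa A^4)\rceil$. Given a small square of side $\rho$,
choose an admissible $q$ with $C/\rho\le q\le(2/A)^3C/\rho$. Divide the
square into $M^2$ equal squares. These have side at most $\kappa A/q$. At
least $(\kappa/20)M^2$ of them contain a good point, and so miss $X$.
Iterating, we get
$$\dim X\le2+\frac{\log(1-\kappa/20)}{\log M}.$$
Since $A\le\sqrt2-1$, we have $\log M=O(\log(1/A))$. This proves the upper
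bound in Theorem \ref{main2}.

\section{The Lower Bound}

In this section $A=r-\sqrt{r^2-1}$. Let $N=\fl{\eps r}$, where $\eps$ is a
small absolute constant, so that $NA\le\eps$. We may assume that $r$ is
large, by increasing $C_2$. We construct a Cantor set of parameters for
which an infinite staircase of columns and rows prevents some orbit from
closing up.

\subsection{The Parameters}

We have $A^t=q_ta-p_t$, where $(p_0,q_0)=(-1,0)$, $(p_1,q_1)=(1,2)$, and
both sequences satisfy $x_{t+1}=2rx_t-x_{t-1}$. For $t\ge1$, the integer
$q_t$ is even and prime to $p_t$, and
$$p_t\equiv\pm1\pmod{r+1},\qquad q_{t+1}\ge rq_t,\qquad q_tA^t\le3A .$$

Choose integers $\beta_t\in(N,2N]$ and $S_t\in(2N,3N]$ for $t\ge1$. With
$L=\fl{(r+1)/4}$ and $c_L$ as in (\ref{cL}), put
$$x_0=-\sum_{t\ge1}\beta_tA^t,\qquad c=c_L-\sum_{t\ge1}S_tA^t .$$
Then $d=2(x_0-c)$ is close to $\frac14$. The pairs $(x_0,c)$ form a
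self-similar Cantor set, defined by $N^2$ similarities of ratio $A$ with
disjoint images. Its dimension [{\bf F}] is
$$\frac{2\log N}{\log(1/A)}\ge2-\frac{C_2}{\log(1/A)} .$$
This exceeds $1$, so we can discard the non-generic parameters without
changing it. We will show that each remaining $(c,d)$ belongs to an
aperiodic orbit. This orbit is unbounded by Theorem \ref{main1}, and it
contains the image of $(c,d)$ under one of countably many affine
isomorphisms. The lower bound follows.

\begin{lemma}\label{mono}
Let $t\ge1$, $|j|\le100Nq_t$ and $0<\delta\le100NA^t$. Then
$\chi(c+ja+\delta)-\chi(c+ja)$ is $1$ if $x_0+ja\in[-\delta,0)+\Z$, and is
$0$ otherwise. For each $t$, the integers $j$ for which the value $1$ can
occur are at least $q_t$ apart.
\end{lemma}

\startproof
We have $y_0=2c_L+\sum_h(\beta_h-2S_h)A^h$. Since
$q_tA^h\equiv q_hA^t$ mod $1$, we have $\|q_tA^h\|\le3A^{|t-h|+1}$. Also
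$$2q_tc_L=\frac{2L(p_t+A^t)}{r+1}-\frac{q_t}2\equiv\frac12+O(1/r)\pmod1 .$$
Hence
$$q_t(y_0+ja)\equiv q_ty_0+jA^t\equiv\tfrac12+O(\eps)+O(1/r)\pmod1 .$$
So $\|y_0+ja\|\ge1/(3q_t)>100NA^t$. Thus only the first term of
$\chi(c+ja)=\fl{x_0+ja}-\fl{y_0+ja}$ can change when $\delta$ is added.
The last claim holds because
$\|ha\|\ge1/q_t-A^t>100NA^t$ for $0<h<q_t$.
\endproof

Put $\gamma_t=S_t+S_{t+1}\in(4N,6N]$. For $t\ge2$ define
$$\mu_t=\frac12-\sum_{h=1}^{t-1}\gamma_hq_h,\qquad
\xi_t=\sum_{h=1}^{t-1}\beta_hq_h,\qquad \tau_t=\tau(\mu_t).$$
Modulo $1$ we have $\Delta(\frac12)\equiv(1+1/A)\sum S_hA^h\equiv\sum\gamma_hA^h$,
and therefore
$$\Delta(\mu_t)\equiv\sum_{h\ge t}\gamma_hA^h,\qquad
x_0+\xi_ta\equiv-\sum_{h\ge t}\beta_hA^h .$$
The first sum is less than $7NA^t$, and $\beta_h<\gamma_h$. By (\ref{res}),
genericity and Lemma \ref{mono},
\begin{equation}\label{neg}
b(j+\mu_t)\ge e(j)\ \text{ for }|j|\le100Nq_t,\qquad
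b(\xi_t+\mu_t)>e(\xi_t).
\end{equation}
The integers at which the inequality is strict are at least $q_t$ apart.
Finally, since $r$ is large,
\begin{equation}\label{pos}
0<\xi_t<\tau_t<7Nq_{t-1},\qquad \tau_t-\xi_t\ge Nq_{t-1}.
\end{equation}

\subsection{The Staircase}

Put $H_1=40Nq_1$. For $t\ge2$, let $H_t$ be either $40Nq_t$ or
$(40N+1)q_t$. Lemma \ref{mono} gives
\begin{equation}\label{incr}
e(j+H_t)\ge e(j)\quad\text{for }|j|\le100Nq_t .
\end{equation}
We choose $H_t$ so that equality holds whenever $j$ is within $20$ of
$\tau_{t+1}-H_t/2$. This is possible because the two candidates for that
point are $q_t/2$ apart, while the exceptional $j$ of Lemma \ref{mono} are
at least $q_t$ apart.

\begin{lemma}[Staircase]
Let $t\ge2$. An orbit of level $-\frac12$ cannot cross column $\mu_t$ at a
height in $[H_{t-1}-1,H_t+1]$. It cannot pass through row $H_t$ with
$\mu_{t+1}<\sigma<\mu_t$.
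\end{lemma}

\startproof
At such a crossing, (\ref{pos}) shows that $I_i$ lies in
$[-100Nq_t,100Nq_t]$ and has $\xi_t$ in its interior. By (\ref{neg}) the
level is at most $-1$.

For such a passage, the Row Lemma gives windows with $e[J]=b[J']$. Put
$J''=J'-\mu_{t+1}$. Both $J$ and $J''$ are centered within $8Nq_t$ of $0$,
so $\xi_{t+1}\in J''$. By (\ref{neg}), $b[J']\ge e[J'']+1$. Now $J''=J+h$,
where $|h-(\sigma-\mu_{t+1})|\le6$. If $h\ge0$, then $e[J'']\ge e[J]$ by
(\ref{incr}). If $h<0$, then both windows are centered within $10$ of
$\tau_{t+1}$, and $e[J'']=e[J]$ by the choice of $H_t$. In either case
$b[J']>e[J]$, a contradiction.
\endproof

By (\ref{neg}) and the Column Lemma, some orbit crosses column $\mu_2$ with
$u_i=\xi_2$. By (\ref{pos}), the interval $I_i$ has length less than
$30N<q_2$. So it contains no other $j$ with $e(j)\ne b(j+\mu_2)$, and the
level is $-\frac12$.

At any time when $k_i\notin\{H_2,H_3,\dots\}$, let $t\ge2$ be least with
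$k_i<H_t$. Say that the orbit is {\it on the right\/} if $\sigma_i>\mu_t$,
and {\it on the left\/} otherwise. Consider a stretch of time during which
$k_i=H_t$. By the Staircase Lemma, the orbit crosses neither $\mu_t$ nor
$\mu_{t+1}$ in entering, traversing or leaving this stretch, and it does not
pass through the row between these columns. So it is on the same side before
and after the stretch.

It follows that the side changes only when the orbit crosses column $\mu_2$
at height less than $H_1$. By (\ref{neg}) and the Column Lemma, $\sigma$
decreases at every such crossing. Thus our orbit moves once from the right
to the left, and never moves back. It is aperiodic. This completes the
proof of Theorem \ref{main2}.

\section{Typical Kites}

\subsection{Averaging}

When $a$ is very close to a rational number, the level is close to an
explicit piecewise linear function. For $0<D<1$, let $\chi_D$ be the
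indicator function of $\{t:\|t\|<D/2\}$.

\begin{lemma}[Averaging]
Let $p/q$ be a reduced fraction, and suppose $\omega=q\alpha-p$ satisfies
$0<q|\omega|<1$. Suppose $qd\equiv D$ mod $2$, with $0<D<1$. Let $E\ge1$
bound the modulus of all sums of fewer than $q$ consecutive terms
$\chi(t+j\alpha)-d$. If $I$ is an interval with $|\omega|\,|I|\le L$, then
$$\sum_{j\in I}\chi(t+j\alpha)=d|I|+\frac1{q|\omega|}
\int_{qt+\omega I}(\chi_D-D)+O(E+L).$$
If $qd<1$, we can take $E=O(1)$.
\end{lemma}

\startproof
By Hermite's identity, for $qt'\not\equiv\pm D/2$ mod $1$,
$$\sum_{l=0}^{q-1}\chi(t'+lp/q)=\fl{qt'+qd/2}-\fl{qt'-qd/2}
=qd+\chi_D(qt')-D .$$
Replacing $p/q$ by $\alpha$ moves each point by less than $|\omega|$. This
changes the sum by $O(1)$, and does not change it unless $qt'$ is within
$q|\omega|$ of $\pm D/2$ mod $1$. This already gives the last claim.

Cut $I$ into blocks of $q$ terms and one shorter block, which contributes an
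error $O(E)$. From one block to the next, $qt'$ advances by $q\omega$
mod $1$. So only $O(L+1)$ blocks are exceptional. The main terms form a
Riemann sum, with mesh $q|\omega|$, for a function of variation $O(L+1)$.
\endproof

From now on, constants may depend on $A$, but they are uniform on compact
sets where $1/A$ is not an integer. Let $P/Q$ be a reduced fraction, and put
$$\omega=Qa-P,\qquad \Lambda=\frac1{Q|\omega|},\qquad Q^*=2P-Q=AQ-2\omega .$$
We assume that $\Lambda$ is large. The fraction $P/Q^*$ is reduced, and
$Q^*a^*-P=-\omega/A$. Let $D_0$ be a small constant. Suppose that
$Qd\equiv D$ and $Q^*d\equiv D^*$ mod $2$, where
\begin{equation}\label{D}
D_0<D<2D_0,\qquad |D^*-AD|<D_0^2 .
\end{equation}

We give the orbit at time $i$ the {\it slow coordinates\/}
$$\theta=Qc+\omega\,\tau(\lambda_i),\qquad \eta=\frac{|\omega|\,|I_i|}{2A}.$$
They change by $O(|\omega|)$ at each step. Apply the Averaging Lemma to $e$
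with $P/Q$ and to $b$ with $P/Q^*$, and let $E$ be a bound that works for
both. The {\it slow phases\/} of $j$ and $\nu$ are
\begin{equation}\label{phases}
Qc+j\omega\qquad\text{and}\qquad Q^*c/A+P/2-\nu\omega/A .
\end{equation}
The center of $I_i+\lambda_i$ is $-A\tau(\lambda_i)-2c+O(1)$, and
$Q^*+2\omega=AQ$. So, up to $O(|\omega|)$, the slow phases of $I_i$ and of
$I_i+\lambda_i$ fill the intervals
$$\mathcal I=[\theta-A\eta,\ \theta+A\eta],\qquad
\mathcal I^*=[\theta+P/2-\eta,\ \theta+P/2+\eta].$$
The two factors in front of the integrals are $\Lambda$ and $\Lambda+O(1)$,
and the terms $d|I_i|$ cancel. By (\ref{D}), for bounded $\eta$ we get
\begin{equation}\label{slow}
\ell=\Lambda D\big(\mu-A\mu^*+O(D_0)\big)+O(E),
\end{equation}
where
$$\mu=\frac1D\int_{\mathcal I}\chi_D,\qquad
\mu^*=\frac1{D^*}\int_{\mathcal I^*}\chi_{D^*}.$$
Thus $\mu$ and $\mu^*$ count the integers in $\mathcal I$ and
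$\mathcal I^*$, except that an integer very near an endpoint counts
fractionally.

\subsection{The Barrier}

Let $M=\fl{1/A}+1$, so that $M\ge2$ and $A(M-1)<1<AM$. Put
$\phi=\|\theta\|\in[0,\frac12]$. The interval $\mathcal I$ acquires its
first integer at $\eta=\phi/A$, and its second at $\eta=(1-\phi)/A$. The
interval $\mathcal I^*$ acquires its $M$th integer at
$$\eta=\frac{M-1}2+\Big\|\theta+\frac{P+M-1}2\Big\| .$$
We define a curve $\eta=\zeta(\phi)$ in two cases. In each case, the strict
inequality is checked at $\phi=0$ and $\phi=\frac12$.

\medskip\noindent{\bf Case 1: $P+M$ is odd.} Put $\zeta=\phi/A$. Then
$\zeta<(M-1)/2+\phi$. So just above the curve, $\mu\ge1$ and
$\mu^*\le M-1$. Hence $\mu-A\mu^*\ge1-A(M-1)>0$.

\medskip\noindent{\bf Case 2: $P+M$ is even.} Put $\zeta=M/2-\phi$. Then
$\zeta<(1-\phi)/A$. So just above the curve, $\mu\le1$ and $\mu^*\ge M$.
Hence $\mu-A\mu^*\le1-AM<0$.

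\medskip
Choose a small constant $\rho>0$, and then choose $D_0$ much smaller. The
bounds above hold throughout the {\it band\/}
$\zeta+\rho<\eta<\zeta+3\rho$. When $\Lambda$ is large, an orbit cannot jump
over the band. So (\ref{slow}) gives the following result.

\begin{lemma}[Barrier]
There is a constant $C$ with the following property. Suppose that (\ref{D})
holds and $\Lambda>C(E+|\ell|)$. If an orbit of level $\ell$ is below the
band at one time, then it is below the band at all times. In particular it
is bounded.
\end{lemma}

\subsection{Proof of Theorem \ref{main3}}

We show that $V$ exists as soon as one fraction $P/Q$ has $\Lambda$ larger
than a constant $\Lambda_0$. This suffices. Indeed, cover
$\{A:1/A\notin\Z\}$ by open intervals on which $\Lambda_0$ can be taken
constant. Within each interval, the condition $Q|Qa-P|<1/\Lambda_0$ for some
$P/Q$ defines an open set. It contains the rationals and the numbers that
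are not badly approximable. Let $G$ be the union of these sets.

Take generic $(c,d)$ with $D=Qd\in(D_0,2D_0)$. Then $D^*=Q^*d$ satisfies
(\ref{D}), and $E=O(1)$. Moreover, $e(j)=1$ only if the slow phase of $j$ in
(\ref{phases}) is within $D/2$ of an integer. Likewise $b(\nu)=1$ only if
the slow phase of $\nu$ is within $D^*/2$ of an integer. So the ones of $e$
and $b$ come in {\it bunches\/}, one for each integer. By the Averaging
Lemma, the bunches have $\Lambda D+O(1)$ and $\Lambda D^*+O(1)$ elements
respectively.

We will find a column $\lambda$ and a level $\ell=\pm\frac12$ such that
\begin{itemize}
\item some orbit of level $\ell$ crosses column $\lambda$ below the band;
\item all such crossings go in the same direction.
\end{itemize}
By the Barrier Lemma this orbit is bounded and stays below the band. It is
aperiodic, because a periodic orbit crosses a column equally often in both
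directions. Consecutive columns have values of $\theta$ that differ by
$O(|\omega|)$, so we may prescribe $\theta$ up to this error. In what
follows, $\rho$ and $D_0$ are small compared to the gaps between the values
of $\eta$ that we name.

\medskip\noindent{\bf Case 1.} Take $\theta\approx A/8$, so that the band
lies just above $\eta=\frac18$. Below the band, $I_i$ meets only one bunch
of $e$. This bunch enters through one endpoint, at $\eta\approx\frac18$.
The interval $I_i+\lambda$ meets no bunch of $b$ if $P$ is odd. If $P$ is
even it meets one, which enters earlier, at $\eta\approx A/8$.

By the Column Lemma, $\sigma$ decreases only when $b(u_i+\lambda)=1$. At
such a crossing $e[I_i]=0$, so the level is not positive. Hence $\sigma$
increases at every crossing of level $\frac12$ below the band.

Now let $u$ run outward through the bunch of $e$. The Column Lemma gives
crossings of levels $\frac12-n,\ \frac32-n,\dots$, where $n$ is $0$ or the
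size of a bunch of $b$. The bunch of $e$ has more than $n$ elements, so the
level $\frac12$ occurs.

\medskip\noindent{\bf Case 2.} Fix $\phi_0<\frac12$ so close to $\frac12$
that $M/2-\phi_0<\phi_0/A$, and take $\theta\approx\phi_0$. Below the band,
$I_i$ meets no bunch of $e$. So $\sigma$ decreases at every crossing there.
The first bunch of $b$ enters $I_i+\lambda$ through one endpoint, at
$\eta\approx\phi_0$ or $\eta\approx\frac12-\phi_0$. This happens below the
band, and before the other endpoint reaches a bunch. Choose $u$ so that
$u+\lambda$ is the innermost element of this bunch. The Column Lemma gives a
crossing of level $-\frac12$.

\medskip
The crossing we found, and its level, depend on finitely many values of the
floor function, none taken at an integer. So they persist for all nearby
$(c,d)$, and so does the rest of the argument. The corresponding points
$(-1)^iz_i$ fill the required open set $V$.
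\endproof

\subsection{Proof of Theorem \ref{main4}}

Let $a_1,a_2,\dots$ be the partial quotients of $a$, and put
$\Sigma_k=a_1+\dots+a_k$. Let $P/Q$ be the $k$th convergent. Then
$\Lambda>a_{k+1}$. A sum of fewer than $Q$ consecutive terms splits into at
most $\Sigma_k$ blocks whose lengths are denominators of convergents. By
the Denjoy--Koksma inequality, the sum of $\chi-d$ over each block has
modulus at most $2$. The relation $a^*=a/(2a-1)$ is unimodular. So the
continued fractions of $a$ and $a^*$ have the same tail, and for large $k$
the convergent $P/Q$ corresponds to $P/Q^*$ [{\bf HW}, \S10.11]. Hence we
can take $E=O(\Sigma_k)$ for both rotations.

For almost every $a$ we have $\limsup a_{k+1}/\Sigma_k=\infty$. Here is the
standard argument. Khinchin [{\bf Kh}] proved that $\Sigma_k/(k\log k)$
converges in measure to $1/\log2$. Hence $\sum1/\Sigma_k$ diverges almost
everywhere, as one sees by integrating over a set where it is bounded.
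Given $a_1,\dots,a_k$, the conditional probability that
$a_{k+1}\ge n\Sigma_k$ is at least a constant times $1/(n\Sigma_k)$.
L\'evy's conditional Borel--Cantelli lemma now gives the claim.

Fix such an $a$, and a sequence of convergents along which
$\Lambda/E\to\infty$. Since $Q^*/Q$ tends to the irrational number $A$, we
have $|hQ+h^*Q^*|\to\infty$ for each nonzero $(h,h^*)\in\Z^2$. By Weyl's
criterion, as $d$ ranges over any fixed interval, the distribution of
$(Qd,Q^*d)$ in $(\R/2\Z)^2$ tends to the uniform one. Condition (\ref{D})
defines a fixed nonempty open subset of this torus. So the set of $d$
satisfying (\ref{D}) infinitely often occupies at least a fixed positive
proportion of every interval. By the Lebesgue density theorem it has full
measure.

Take any orbit whose parameter $d$ lies in this set. Its level is fixed, and
its coordinate $\eta$ at time $0$ tends to $0$ along our sequence. So the
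Barrier Lemma applies for some convergent, and the orbit is bounded. Since
$d\equiv\pm y/2$ mod $1$, the theorem follows.
\endproof

\section{References}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

[{\bf DF}] D. Dolgopyat and B. Fayad, {\it Unbounded orbits for semicircular
outer billiard}, Ann. Henri Poincar\'e {\bf 10}:357--375 (2009).

[{\bf F}] K. J. Falconer, {\it Fractal Geometry}, Wiley (1990).

[{\bf G}] D. Genin, {\it Regular and Chaotic Dynamics of Outer Billiards},
Ph.D. thesis, Pennsylvania State University (2005).

[{\bf GS}] E. Gutkin and N. Sim\'anyi, {\it Dual polygonal billiards and
necklace dynamics}, Comm. Math. Phys. {\bf 143}:431--449 (1992).

[{\bf H}] W. P. Hooper, {\it Renormalization of polygon exchange maps
arising from corner percolation}, Invent. Math. {\bf 191}:255--320 (2013).

[{\bf HW}] G. H. Hardy and E. M. Wright, {\it An Introduction to the Theory
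of Numbers}, Oxford University Press.

[{\bf Kh}] A. Khintchine, {\it Metrische Kettenbruchprobleme}, Compositio
Math. {\bf 1}:361--382 (1935).

[{\bf Ko}] R. Ko{\l}odziej, {\it The antibilliard outside a polygon}, Bull.
Polish Acad. Sci. Math. {\bf 37}:163--168 (1989).

[{\bf M}] J. Moser, {\it Is the solar system stable?}, Math. Intelligencer
{\bf 1}:65--71 (1978).

[{\bf P}] G. Pete, {\it Corner percolation on $\Z^2$ and the square root of
17}, Ann. Probab. {\bf 36}:1711--1747 (2008).

[{\bf S1}] R. E. Schwartz, {\it Unbounded orbits for outer billiards I},
J. Mod. Dyn. {\bf 1}:371--424 (2007).

[{\bf S2}] R. E. Schwartz, {\it Outer Billiards on Kites}, Annals of
Mathematics Studies {\bf 171}, Princeton University Press (2009).

[{\bf S3}] R. E. Schwartz, {\it Outer billiards on the Penrose kite:
compactification and renormalization}, J. Mod. Dyn. {\bf 5}:473--581 (2011),
arXiv:1102.4635.

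[{\bf S4}] R. E. Schwartz, {\it The plaid model and outer billiards on
kites}, arXiv:1511.09091.

[{\bf So}] A. Sorrentino, {\it Unbounded orbits in $C^1$-generic centrally
symmetric strictly convex outer billiards}, arXiv:2610.06418.

[{\bf VS}] F. Vivaldi and A. Shaidenko, {\it Global stability of a class of
discontinuous dual billiards}, Comm. Math. Phys. {\bf 110}:625--640 (1987).

\endgroup

\end{document}
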